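\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\gg{\mathfrak g}
\def\hh{\mathfrak h}
\def\mm{\mathfrak m}
\def\NN{\mathcal N}
\def\OO{\mathcal O}
\def\eps{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\title[Gelfand--Tsetlin systems and exceptional Lie algebras]
{Non-existence of Gelfand--Tsetlin systems and of holomorphic
integrable systems with complete flows on the exceptional Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
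By means of the Kleinian singularity transverse to the subregular nilpotent
orbit, we show that the dual of a complex reductive Lie algebra carries a
holomorphic integrable system with complete flows if and only if no simple
ideal is exceptional, and we deduce that the enveloping algebra of an
exceptional Lie algebra has no subalgebra of Gelfand--Tsetlin type.
\end{abstract}

\maketitle

{\narrower\noindent
2020 Mathematics Subject Classification.
Primary: 37J35. Secondary: 17B08, 17B25, 17B35, 17B63, 32M25, 53D17.

\noindent
Keywords and Phrases: Gelfand--Tsetlin system, complete holomorphic vector
field, exceptional Lie algebra, Slodowy slice, Kleinian singularity,
Harish-Chandra subalgebra.\par}

\tableofcontents

\section{Introduction}

In \cite{KW}, B.~Kostant and N.~Wallach studied the coefficients of the
characteristic polynomials of the upper left corners of a complex square
matrix. These polynomials Poisson commute, and they are as numerous as
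independent commuting functions can be. Kostant and Wallach showed that their
hamiltonian flows exist for all complex times and hence generate a holomorphic
action of a vector group. This {\em Gelfand--Tsetlin system\/} complexifies the
system of Guillemin--Sternberg \cite{GS1}, and it is the classical limit of
the operators which the Gelfand--Tsetlin bases diagonalize.
Colarusso \cite{Co} obtained the corresponding action for the orthogonal Lie
algebras.

Whether the other simple Lie algebras carry systems of this kind is an old
question. The construction rests on a chain of subalgebras \cite{Th}. By
Kr\"ahmer's classification of multiplicity free pairs \cite{Kr}, see also
\cite{He,GS2}, chains of {\em reductive\/} subalgebras yield enough functions
only in the unitary and orthogonal cases. This is a limitation of one method,
and it does not answer the question: for the symplectic Lie algebras,
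non-reductive subalgebras supply the missing functions, cf.\ \cite{MY,PY}.

For an arbitrary simple Lie algebra, two substitutes are available. On the
compact real form, Harada--Kaveh \cite{HK} and Hoffman--Lane \cite{HL} use
toric degenerations to construct systems which generate torus actions; see
\cite{CP} for recent related work. These systems consist of continuous real
functions that are smooth on a dense open set. On the other hand, the argument
shift method of Mishchenko--Fomenko \cite{MF} produces an integrable system of
polynomials, and Sadetov \cite{Sa} extended their existence theorem to all
Lie algebras. These constructions give no control over the flows.
Bolsinov \cite[\S 6]{Bo} points out that integrability in the strong sense
requires complete flows, and he poses their completeness as an open question.

We settle the matter for complex reductive Lie algebras. Our main result,
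Theorem \ref{main}, says that the dual of such a Lie algebra carries an
integrable system with complete flows if and only if none of the simple ideals
is of type $G_2$, $F_4$, $E_6$, $E_7$, or $E_8$. The negative half holds for
arbitrary entire functions, however they are constructed, and it holds even
when the flows are required to be complete only in real time. Thus, for the
exceptional complex Lie algebras, the answer to Bolsinov's question is negative
for every choice of the commuting family. The same conclusion holds for
polynomials on any single regular orbit, and for holomorphic functions on the
dual Poisson Lie group (Theorem \ref{stein2}). In the enveloping algebra, it
rules out Harish-Chandra subalgebras of the size of a Gelfand--Tsetlin
subalgebra (Theorem \ref{quantum}).

The obstruction sits on the singular stratum of codimension two of the
nilpotent cone. An integrable system degenerates to one on that cone. For
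dimension reasons, some non-zero function of the integrals then vanishes on the
stratum. By the theorem of Brieskorn \cite{Br} and Slodowy \cite{Sl}, the
transverse slice is a Kleinian singularity $\CC^2/\Gamma$, and so the leading
term of this function is a $\Gamma$-invariant binary form. We show that
completeness forces this form to have at most two distinct roots. The
tetrahedral, octahedral, and icosahedral groups have no such invariants. In
type $G_2$ there are three possibilities for the pair of roots, and the
monodromy along the stratum excludes all of them.

Completeness itself need not survive a degeneration. We therefore work with a
consequence of it that does, the vanishing of Cauchy integrals along loops in
the time plane. The idea of testing limits of complete vector fields along such
loops is due to Forstneri\v c \cite{Fo} and Buzzard--Forn\ae ss \cite{BF}, and
rescaling at a singular point is the method of Rebelo \cite{Re} and
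Ghys--Rebelo \cite{GR} for semicomplete vector fields; for singular surfaces,
see Guillot \cite{Gu}. To pass from holomorphic functions to polynomials we use
a lemma of Ziglin \cite{Zi}.

All Lie algebras in this paper are complex and all Hamiltonians holomorphic. We
do not decide the analogous question for real polynomials on a general real
Lie algebra.

\section{Chain construction of commuting functions with complete flows}
\label{chains}

We first fix the terminology. The hamiltonian vector field of $f$ is
$\xi_f=\{f,\,\cdot\,\}$. A holomorphic vector field is {\em complete\/} when
every point lies on an integral curve defined on all of $\CC$. Functions
$f_1,\dots,f_l$ are {\em independent\/} when $df_1\wedge\dots\wedge df_l$ is
non-zero on a dense open set. We view the symmetric algebra $S(\gg)$ of a Lie
algebra $\gg$ as the Poisson algebra of polynomials on $\gg^*$. For $\gg$
reductive of rank $r$, write
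\begin{equation}
\dim\gg=2n+r,\qquad b(\gg)=n+r,
\end{equation}
and let $\nu(\gg)$ be the number of exceptional simple ideals of $\gg$. The
regular coadjoint orbits have dimension $2n$, whence a family of independent
commuting functions on $\gg^*$ has at most $b(\gg)$ members. An {\em integrable
system\/} is such a family with exactly $b(\gg)$ members.

The results of this section are essentially known \cite{Th,KW,Co,MY}.

\begin{prop}
\label{thimm}
Let $\hh_1\subseteq\dots\subseteq\hh_k=\gg$ be Lie subalgebras. The members of
the algebras $S(\hh_i)^{\hh_i}$ commute with each other, and each of them has a
complete hamiltonian vector field on $\gg^*$.
\end{prop}

\begin{proof}
A member $f$ of $S(\hh_i)^{\hh_i}$ commutes with all of $S(\hh_i)$. This
implies the first claim. It also implies that, along a local integral curve
$x(t)$ of $\xi_f$, the restriction of $x(t)$ to $\hh_i$ is constant, and hence
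so is $a=df_{x(t)}\in\hh_i$. Thus $x(t)$ solves the linear equation
$\frac d{dt}x(u)=x([a,u])$, $u\in\gg$, and extends to an entire curve. By the
identity theorem, the extension is an integral curve.
\end{proof}

\begin{prop}
\label{classical}
A reductive Lie algebra $\gg$ with $\nu(\gg)=0$ has a chain of subalgebras
whose invariants include $b(\gg)$ independent polynomials.
\end{prop}

\begin{proof}
Chains in the summands of a direct sum can be concatenated, and the abelian
case is trivial. For $\mathfrak{so}_\ell$, the standard chain has the required
property \cite{GS2,Co}. For $\mathfrak{gl}_\ell$, the coefficients of the
characteristic polynomials of the corners define a surjection onto
$\CC^{\ell(\ell+1)/2}$ \cite{KW}. Hence those other than the trace are
independent on the traceless matrices. This settles the case of
$\mathfrak{gl}_\ell/\CC\cong\mathfrak{sl}_\ell$.

Let $(V,\omega)$ be a symplectic space with basis $e_1,\dots,e_{2\ell}$, the
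planes $\langle e_{2i-1},e_{2i}\rangle$ being mutually orthogonal, with
$\omega(e_{2i-1},e_{2i})=1$. Identify $S^2V$ with $\mathfrak{sp}(V)$ by letting
$vw$ act as $\omega(v,\cdot)w+\omega(w,\cdot)v$. The dual is the space of
symmetric bilinear forms $q$ on $V$. Let $V_k=\langle e_1,\dots,e_k\rangle$.
Then $\hh_k=S^2V_k$ is a subalgebra. Its members map $V$ into $V_k$, so they act
on $V_k$ with trace zero, and they preserve $\omega|_{V_k}$. Hence the
coefficients of
\[
D_k(\lambda)=\det\bigl((q+\lambda\omega)|_{V_k}\bigr)
\]
lie in $S(\hh_k)^{\hh_k}$. Transposition shows that $D_k$ is even in $\lambda$.
Thus $D_{2j+1}$ has $j+1$ coefficients, and the monic polynomial $D_{2j+2}$ has
$j+1$ further ones. For $0\le j<\ell$, this makes
$\ell(\ell+1)=b(\mathfrak{sp}(V))$ functions.

Since $D_k$ involves only $q|_{V_k}$, the Jacobian is block triangular. It
therefore suffices to show that, for one choice of $q|_{V_{k-1}}$, the $j+1$
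coefficients of $D_k$ are independent functions of the entries $q(e_i,e_k)$,
$i\le k$. Let $k=2j+1+\delta$ with $\delta\in\{0,1\}$. Take $q|_{V_{k-1}}$
diagonal, with entries $1$ in the odd places and distinct entries
$a_1,\dots,a_j$ in the even places. Put $q(e_{2i},e_k)=c_i$ for $i\le j$ and
$q(e_k,e_k)=c_0$, and let the other entries be zero. Then
\[
D_k(\lambda)=\Bigl(\delta\lambda^2+c_0-\sum_{i=1}^j\frac{c_i^2}{\lambda^2+a_i}\Bigr)
\prod_{i=1}^j(\lambda^2+a_i).
\]
By partial fractions, the $j+1$ coefficients take arbitrary values.
\end{proof}

\section{Hamiltonian flows near a stratum of Kleinian singularities}
\label{local}

\subsection{The Cauchy property}

Let $\Omega$ be an open ball in $\CC^N$ or all of $\CC^N$, let $X$ be a closed
analytic subset of $\Omega$, and let $\xi$ be a holomorphic vector field on
$X$. By Cartan's Theorem B, $\xi$ extends to a vector field on $\Omega$ tangent
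to $X$; the choice of extension will not matter.

A {\em time loop\/} is a $C^1$ map $\sigma\colon[0,1]\to\CC$ with
$\sigma(0)=\sigma(1)$. A {\em solution of $\xi$ over\/} $\sigma$ is a $C^1$ map
$\gamma\colon[0,1]\to\Omega$ such that
\begin{equation}
\label{ode}
\gamma'(s)=\sigma'(s)\,\xi(\gamma(s)).
\end{equation}
We do not require $\gamma$ to be closed. A solution that starts in $X$ stays in
$X$.

\begin{defi}
The vector field $\xi$ has the {\em Cauchy property\/} on $X$ when
\begin{equation}
\label{cauchy}
\int_0^1\psi(\gamma(s))\,\sigma(s)^j\sigma'(s)\,ds=0
\end{equation}
for every time loop $\sigma$, every solution $\gamma$ over $\sigma$ in $X$,
every polynomial $\psi$ on $\CC^N$, and every integer $j\ge0$. When $X$ is a
Poisson space, a {\em Cauchy algebra\/} on $X$ is a Poisson commutative algebra
of holomorphic functions $f$ such that each $\xi_f$ has the Cauchy property.
\end{defi}

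The Cauchy property passes to analytic subsets to which $\xi$ is tangent. It is
unaffected by a linear change of coordinates and by multiplication of $\xi$ by
a non-zero constant.

\begin{prop}
\label{limit}
For small $\eps>0$, let $\xi_\eps$ be a holomorphic vector field on
$\Omega_\eps\subseteq\CC^N$ with the Cauchy property on
$X_\eps\subseteq\Omega_\eps$. Suppose that each compact subset of $\Omega$ lies
in $\Omega_\eps$ for small $\eps$, and that $\xi_\eps\to\xi$ uniformly on it as
$\eps\to0$. Suppose also that every point of $X$ is a limit of points
$x_\eps\in X_\eps$. Then $\xi$ has the Cauchy property on $X$.
\end{prop}

\begin{proof}
Let $\gamma$ be a solution of $\xi$ over $\sigma$ in $X$, and choose
$x_\eps\to\gamma(0)$. Solutions of \eqref{ode} depend continuously on the
initial value and on the vector field. Hence, for small $\eps$, the solution of
$\xi_\eps$ over $\sigma$ that starts at $x_\eps$ exists on $[0,1]$, and it
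converges uniformly to $\gamma$. Now pass to the limit in \eqref{cauchy}.
\end{proof}

\begin{prop}
\label{complete}
Let $Y$ be a reduced complex Poisson space and $F=(f_1,\dots,f_l)$ a family of
commuting holomorphic functions on $Y$. Suppose that the $\xi_{f_i}$ restrict
to complete vector fields on a dense open subset $Y^\circ$ of the regular
locus. Let $\Phi\colon Y\to\CC^N$ be a holomorphic map which identifies an open
subset $U$ of $Y$ with $X\subseteq\Omega$. Then, for every function $\varphi$
holomorphic near $F(U)$, the vector field $\xi_{\varphi\circ F}$ has the Cauchy
property on $X$.
\end{prop}

\begin{proof}
The $\xi_{f_i}$ commute and hence generate a holomorphic $\CC^l$-action on
$Y^\circ$. Let $\gamma$ be a solution of $\xi_{\varphi\circ F}$ over $\sigma$
that starts at a point $p$ of $U\cap Y^\circ$. Since $F$ is constant along
$\gamma$, this is a solution of $\sum a_i\xi_{f_i}$, where $a=d\varphi_{F(p)}$.
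Hence $\gamma=u\circ\sigma$, where
$u(t)=\bigl((t-\sigma(0))a\bigr)\cdot p$. The function $\psi\circ\Phi\circ u$
is entire, and \eqref{cauchy} is Cauchy's theorem. By continuous dependence on
the initial value, \eqref{cauchy} then holds for arbitrary $p\in U$.
\end{proof}

\subsection{Binary forms}

Give $\CC^2$ its standard symplectic structure. The {\em roots\/} of a non-zero
binary form are its zeros in $\PP^1$.

\begin{prop}
\label{binary}
Let $P$ be a non-zero binary form with at least three distinct roots, and let
$\Gamma\subset\mathrm{SL}_2(\CC)$ be finite. There are a time loop $\sigma$, a
solution $\gamma$ of $\xi_P$ over $\sigma$, a homogeneous $\Gamma$-invariant
polynomial $\psi$, and an integer $j\ge0$ for which the integral in
\eqref{cauchy} is non-zero.
\end{prop}

\begin{proof}
Let $d$ be the degree of $P$ and $m$ the least multiplicity of a root. Then
$3m\le d$, and so $q=d-2m$ is positive. Choose linear coordinates $u,v$ with
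$\{u,v\}=1$ such that $v=0$ is a root of multiplicity $m$. With $\tau=v/u$,
\[
P=u^d\tau^mQ(\tau),\qquad Q(0)\ne0 .
\]
By Euler's identity, $\{P,\tau\}=d\cdot P/u^2$. For $\zeta$ in a small punctured
disc, the formulas
\[
\tau=\zeta^d,\qquad u=\zeta^{-m}Q(\zeta^d)^{-1/d}
\]
define a point $c(\zeta)$ of the smooth curve $P=1$. Let $t(\zeta)$ be the
holomorphic function on the disc with $t(0)=0$ and
\[
t'(\zeta)=u^2\zeta^{d-1}=\zeta^{q-1}Q(\zeta^d)^{-2/d}.
\]
It vanishes to order $q$ at the origin. The vectors $c'(\zeta)$ and
$t'(\zeta)\,\xi_P(c(\zeta))$ are tangent to the curve $P=1$, and the
differential of $\tau$ takes the same non-zero value on both. Hence they
coincide. For small $\delta>0$, the path $\gamma(s)=c(\delta e^{2\pi is})$ is
therefore a solution over the time loop $\sigma(s)=t(\delta e^{2\pi is})$.

The function $u\circ c$ has a pole at $\zeta=0$, and $u$ is integral over
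$\CC[u,v]^\Gamma$. Hence there is a homogeneous invariant $\psi_0$ such that
$\psi_0\circ c$ has a pole, of order $a\ge1$, say. Let $\psi=\psi_0^q$ and
$j=a-1$. The order of $\psi(c(\zeta))\,t(\zeta)^jt'(\zeta)$ at the origin is
\[
-aq+(a-1)q+(q-1)=-1 .
\]
Thus this function has a non-zero residue, and the integral is $2\pi i$ times
that residue.
\end{proof}

\subsection{The local model}
\label{model}

Suppose that $X\subseteq\Omega$ is a Poisson space. Let $\Gamma$ be a
non-trivial finite subgroup of $\mathrm{SL}_2(\CC)$. Let $W=W_1\times W_2$,
where $W_1$ is a domain in $\CC^{2k}$, with coordinates $y$, and $W_2$ is a
$\Gamma$-invariant ball about the origin of $\CC^2$, with coordinates $z$. A
{\em Kleinian chart with group\/} $\Gamma$ is a holomorphic map
$\kappa\colon W\to X$ that induces an isomorphism from $W/\Gamma$ onto an open
subset of $X$ on whose regular locus the bracket is non-degenerate.

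The group $\Gamma$ acts freely where $z\ne0$. There the Poisson tensor lifts to
a non-degenerate $\Gamma$-invariant one. The locus $z=0$ has codimension two,
so the lift extends holomorphically to $W$. The extension is non-degenerate,
since the zero set of its top exterior power would otherwise be a hypersurface.
By continuity, $\kappa$ is a Poisson map. Since $\Gamma$ fixes no non-zero
linear form in $z$, we have $\{y_i,z_j\}=0$ along $z=0$. Consequently the matrix
$\{y_i,y_j\}(y,0)$ is invertible, and
\begin{equation}
\label{rho}
\rho(y)=\{z_1,z_2\}(y,0)\ne0,\qquad y\in W_1 .
\end{equation}

\begin{thm}
\label{leading}
Let $\kappa$ be a Kleinian chart, and let $f$ be a holomorphic function on $X$
such that $\xi_f$ has the Cauchy property. Suppose that, for some $d\ge1$,
\[
f(\kappa(y,z))=\sum_{i\ge d}P_i(y;z),
\]
with $P_i$ homogeneous of degree $i$ in $z$. Then, for every $y\in W_1$, the
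$\Gamma$-invariant binary form $P_d(y;\cdot)$ is zero or has at most two
distinct roots.
\end{thm}

\begin{proof}
Substitute $z=\eps w$ in the hamiltonian vector field of $f\circ\kappa$,
multiply by $\eps^{2-d}$, and denote the result by $\eta_\eps$. On compact
subsets of $W_1\times\CC^2$, the derivatives of $f\circ\kappa$ with respect to
$y$ are $O(\eps^d)$, and those with respect to $z$ are
$\eps^{d-1}\partial_wP_d(y;w)+O(\eps^d)$. Hence the $y$-components of
$\eta_\eps$ are $O(\eps)$, and $\eta_\eps$ converges, uniformly on compact
sets, to
\[
\eta=\rho(y)\Bigl(\frac{\partial P_d}{\partial w_1}\frac{\partial}{\partial w_2}
-\frac{\partial P_d}{\partial w_2}\frac{\partial}{\partial w_1}\Bigr).
\]

Suppose that $P_d(y_0;\cdot)$ is non-zero and has at least three distinct
roots. In view of \eqref{rho}, Proposition \ref{binary} applies to
$\rho(y_0)P_d(y_0;\cdot)$. It yields a time loop $\sigma$, a solution
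$(y_0,w(s))$ of $\eta$ over $\sigma$, a homogeneous invariant $\psi$, and an
integer $j\ge 0$ such that
\begin{equation}
\label{nonzero}
\int_0^1\psi(w(s))\,\sigma(s)^j\sigma'(s)\,ds\ne0 .
\end{equation}
For small $\eps$, the solution $(y_\eps,w_\eps)$ of $\eta_\eps$ over $\sigma$
with the same initial value exists, and it converges uniformly to $(y_0,w)$.
Then $\gamma_\eps=\kappa(y_\eps,\eps w_\eps)$ is a solution of $\xi_f$ over the
time loop $\eps^{2-d}\sigma$, and it converges uniformly to the point
$p=\kappa(y_0,0)$.

Being invariant, $\psi(z)$ descends to a holomorphic function on $X$ near $p$.
This function is the restriction of a power series centered at $p$ and is
therefore a uniform limit of polynomials on a fixed neighborhood of $p$. For
small $\eps$, the path $\gamma_\eps$ lies in that neighborhood. The Cauchy
property and the homogeneity of $\psi$ now give
\[
\int_0^1\psi(w_\eps(s))\,\sigma(s)^j\sigma'(s)\,ds=0 .
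\]
In the limit $\eps\to0$, this contradicts \eqref{nonzero}.
\end{proof}

Call $\Gamma$ {\em exceptional\/} when it is binary tetrahedral, octahedral, or
icosahedral. The smallest orbits of these groups in $\PP^1$ have $4$, $6$, and
$12$ points, respectively. For exceptional $\Gamma$, the conclusion of Theorem
\ref{leading} is therefore that $P_d=0$.

\begin{thm}
\label{stein1}
Let $Y$ be a reduced irreducible Stein Poisson space of dimension $2n$ whose
regular locus is symplectic. Suppose that the germ of $Y$ at some point is
isomorphic to that of $\CC^{2n-2}\times\CC^2/\Gamma$ at the origin, with
$\Gamma$ exceptional. Then there are no $n$ independent commuting holomorphic
functions on $Y$ whose hamiltonian vector fields are complete on the regular
locus.
\end{thm}

\begin{proof}
Let $F$ be such a family, and take a Kleinian chart $\kappa$ at the given point.
The $z$-derivatives of $F\circ\kappa$ vanish along $z=0$, by invariance. Hence
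the components of $F(\kappa(y,0))$ commute relative to the non-degenerate
bracket $\{y_i,y_j\}(y,0)$, and this map has rank at most $n-1$. Choose $y_0$
near which its rank is constant, and let $p=\kappa(y_0,0)$. There is a non-zero
holomorphic germ $\varphi$ at $F(p)$ such that $f=\varphi\circ F$ vanishes at
$\kappa(y,0)$ for $y$ near $y_0$. Since $F$ is independent, the germ of $f$ at
$p$ is non-zero.

Since $Y$ is Stein, finitely many global functions embed a neighborhood of $p$
in a ball. By Proposition \ref{complete}, $\xi_f$ has the Cauchy property there.
Shrink the chart, and apply Theorem \ref{leading} to the first non-zero term in
the expansion of $f\circ\kappa$. This yields a contradiction.
\end{proof}

\begin{rema}
Single-valuedness of the solutions would not suffice for these arguments. On
the surface $x_1^2+x_2^3+x_3^5=0$, the flow of the Hamiltonian $x_3$ is given by
elliptic functions. The factors $\sigma^j$ in \eqref{cauchy} detect their poles.
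\end{rema}

\section{Commuting polynomials on the fibers of the coadjoint quotient}
\label{fibers}

Let $\gg$ be reductive, with adjoint group $G$, and let
$\chi\colon\gg^*\to\CC^r$ be given by homogeneous generators of $S(\gg)^\gg$.
Let $\NN=\chi^{-1}(0)$ be the nilpotent cone. We use the following results of
Kostant \cite{Ko}. Every fiber $X$ of $\chi$ is a reduced, irreducible, normal
variety of dimension $2n$. Its regular locus is a single regular orbit, and
every regular orbit arises in this way. The degree filtration of $\CC[X]$ has
associated graded algebra $\CC[\NN]$. Since all fibers have the same dimension,
$\chi$ is an open map.

\subsection{The subregular stratum}

Let $\gg_1$ be an exceptional simple Lie algebra, with adjoint group $G_1$ and
nilpotent cone $\NN_1$. Let $\OO_1\subset\NN_1$ be the subregular orbit, which
has codimension two, and let $e_1\in\OO_1$. We need the theorem of Brieskorn
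and Slodowy in the following form \cite{Br}, \cite[\S\S 6.2, 7.5, 8.3, 8.4]{Sl}.

\begin{prop}
\label{BS}
There are an affine subspace $S$ of $\gg_1^*$ through $e_1$, complementary to
the tangent space of $\OO_1$, and a holomorphic germ
$\varpi\colon(\CC^2,0)\to(S\cap\NN_1,e_1)$ which identifies its target with the
germ of $\CC^2/\Gamma$. The group $\Gamma$ is binary tetrahedral for $E_6$ and
$F_4$, binary octahedral for $E_7$, and binary icosahedral for $E_8$. For
$G_2$, it is the quaternion group of order eight. In that case, $S$ and
$\varpi$ can be chosen so that a subgroup of the stabilizer of $e_1$ in $G_1$
preserves $S$ and acts on the germ as $\Gamma'/\Gamma$, where $\Gamma'$ is the
binary octahedral group. \qed
\end{prop}

\begin{thm}
\label{subregular}
Let $\gg=\gg_1\oplus\gg'$, with $\gg_1$ as above, let $\OO'$ be a nilpotent
coadjoint orbit of $\gg'$, and let $X=\NN_1\times\overline{\OO'}$. Let
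$f\in\CC[X]$ be such that $\xi_f$ has the Cauchy property. If $f$ vanishes on
$\OO_1\times\OO'$, then $f=0$.
\end{thm}

\begin{proof}
Choose $e'\in\OO'$, and let $\mm\subseteq\gg$ be a complement to the isotropy
subalgebra of $e=(e_1,e')$. The map $(y,s)\mapsto\exp(y)\cdot(s,e')$ from
$\mm\times S$ to $\gg_1^*\times\OO'$ is biholomorphic near $(0,e_1)$, and the
preimage of $X$ is $\mm\times(S\cap\NN_1)$. Hence, on a small $W$,
\[
\kappa_g(y,z)=g\exp(y)\cdot(\varpi(z),e')
\]
is a Kleinian chart of $X$, for every $g\in G$. Expand
\[
f\bigl(g\cdot(\varpi(z),e')\bigr)=\sum_{i\ge0}P_i(g;z)
\]
into forms of degree $i$ in $z$. Their coefficients are holomorphic in $g$, and
$P_0=0$ by hypothesis.

Suppose $f\ne0$. Since $X$ is irreducible, there is a least $d\ge1$ such that
$P_d$ is not identically zero on $G$. The expansion of $f\circ\kappa_g$ begins
with $P_d(g\exp(y);z)$. By Theorem \ref{leading}, for every $g\in G$, the form
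$P_d(g;\cdot)$ is zero or has at most two distinct roots. When $\Gamma$ is
exceptional, this forces $P_d=0$, a contradiction.

There remains the case of $G_2$. Here $\Gamma$ acts on $\PP^1$ through the Klein
four-group. This action has no fixed point and exactly three orbits with two
points, the pairs of opposite vertices of the octahedron. An invariant form has
the same multiplicity at both points of such a pair. Hence $P_d(g;\cdot)$ lies
in the union of three lines $L_1,L_2,L_3$ in the space of forms of degree $d$,
one for each pair. The connected complex manifold $G$ is not a finite union of
proper analytic subsets. Thus one of these lines, say $L_1$, contains
$P_d(g;\cdot)$ for all $g$.

Choose $\tilde c\in\Gamma'$ that permutes the three pairs cyclically. By
Proposition \ref{BS}, there is a $c\in G_1$ with
$c\cdot\varpi(z)=\varpi(\tilde cz)$. Then $P_d(gc;z)=P_d(g;\tilde cz)$. The
left-hand side lies in $L_1$ and the right-hand side in $L_2$ or $L_3$. Hence
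$P_d=0$, and this is again a contradiction.
\end{proof}

\subsection{Passage to the asymptotic cone}

\begin{prop}
\label{growth}
Let $A$ be an algebra with an exhaustive filtration
$\CC=A_0\subseteq A_1\subseteq\cdots$ such that $R=\gr A$ is a finitely
generated commutative domain. For every commutative subalgebra $C$ of $A$,
\[
\trdeg C\le\trdeg\gr C .
\]
\end{prop}

\begin{proof}
Let $B=\gr C$ and $k=\trdeg B$. Suppose that $C$ contains $l$ algebraically
independent elements. Then $\dim B_{\le N}=\dim(C\cap A_N)$ is at least a
positive constant times $N^l$. Choose homogeneous $u_1,\dots,u_s\in R$ that are
algebraically independent over $B$, where $s=\dim R-k$. The $N^s$ subspaces
$B_{\le N}u^\alpha$, $0\le\alpha_i<N$, form a direct sum inside $R_{\le cN}$,
for a constant $c$. Since $\dim R_{\le cN}=O(N^{k+s})$, we obtain $l\le k$.
\end{proof}

\begin{thm}
\label{poly}
Let $\gg$ be reductive.
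\begin{enumerate}
\item For any fiber $X$ of $\chi$, a Cauchy algebra $B\subseteq\CC[X]$ has
transcendence degree at most $n-\nu(\gg)$.
\item A Cauchy algebra $B\subseteq S(\gg)$ has transcendence degree at most
$b(\gg)-\nu(\gg)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) We first show that $\gr B\subseteq\CC[\NN]$ is a Cauchy algebra. Taking
top degree parts of brackets shows that it is Poisson commutative. A member $h$
of $\gr B$ is a sum of symbols of elements $f_i\in B$, of degrees $m_i$, say.
Represent $f_i$ by a polynomial $\tilde f_i$ of degree $m_i$ on $\gg^*$, and let
\[
h_\eps(x)=\sum_i\eps^{m_i}\tilde f_i(x/\eps).
\]
As $\eps\to0$, these polynomials converge to a polynomial that restricts to $h$
on $\NN$. Up to a constant factor, the dilation from $X$ to $\eps X$ carries the
hamiltonian vector field of $\sum\eps^{m_i}f_i\in B$ to $\xi_{h_\eps}$. Hence
$\xi_{h_\eps}$ has the Cauchy property on $\eps X$. Now $\eps X$ is the fiber of
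$\chi$ over a point that tends to $0$. Since $\chi$ is open, every point of
$\NN$ is a limit of points of $\eps X$. By Proposition \ref{limit}, $\xi_h$ has
the Cauchy property on $\NN$.

Let $\gg_1,\dots,\gg_\nu$ be the exceptional simple ideals. The cone $\NN$ is the
product of the nilpotent cones of all the simple ideals. Let $X_i\subseteq\NN$
arise by replacing the factors for $\gg_1,\dots,\gg_i$ with the closures of the
subregular orbits. Thus $\NN=X_0\supset X_1\supset\dots\supset X_\nu$, and
$X_i$ is the closure of an orbit of dimension $2(n-i)$. The Cauchy property
passes to each $X_i$. By Theorem \ref{subregular}, a member of $\gr B$ that
vanishes on $X_i$ vanishes on $X_{i-1}$. Hence restriction embeds $\gr B$ in
$\CC[X_\nu]$. Its image consists of commuting functions on a symplectic manifold
of dimension $2(n-\nu)$, whence $\trdeg\gr B\le n-\nu$. Proposition
\ref{growth} completes the proof of (1).

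(2) Let $f_1,\dots,f_l\in B$ be algebraically independent. Choose a regular
point of $\gg^*$ at which their differentials are linearly independent, and let
$X$ be the fiber of $\chi$ through it. The tangent space of $X$ there has
codimension $r$, so at least $l-r$ of the restrictions $f_i|_X$ are independent.
By (1), $l-r\le n-\nu$.
\end{proof}

\section{Holomorphic integrable systems with complete flows}
\label{holo}

For a non-zero holomorphic germ $f$ at the origin of $\CC^N$, let $\ini f$
denote its lowest homogeneous part. The following is Ziglin's lemma \cite{Zi};
we include the short proof.

\begin{prop}
\label{ziglin}
The algebra generated by $l$ independent holomorphic germs contains $l$ germs
whose lowest homogeneous parts are algebraically independent.
\end{prop}

\begin{proof}
Let $f_1,\dots,f_l$ be independent members of the algebra that vanish at the
origin, of orders $m_1,\dots,m_l$. Give each $dx_i$ degree one. The order of
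$\Theta=df_1\wedge\dots\wedge df_l$ is $\sum m_i+\delta$ with $\delta\ge0$, and
$\delta=0$ precisely when the $\ini f_i$ are algebraically independent.

If $\delta>0$, let $R$ be a non-zero weighted homogeneous relation among the
$\ini f_i$ of least weighted degree $D$. Choose $i$ with $\partial_iR\ne0$. By
minimality, $\partial_iR(f_1,\dots,f_l)$ has order exactly $D-m_i$. Replace
$f_i$ with $R(f_1,\dots,f_l)$. This multiplies $\Theta$ by
$\partial_iR(f_1,\dots,f_l)$ and raises $m_i$ to a value greater than $D$. Hence
it decreases $\delta$, and the claim follows by induction.
\end{proof}

At a point $p$ where a Poisson tensor vanishes, the cotangent space is a Lie
algebra, with $[df_p,dh_p]=d\{f,h\}_p$.

\begin{thm}
\label{stein2}
Let $M$ be a connected Stein Poisson manifold. Suppose that the Poisson tensor
vanishes at a point $p$ and that the cotangent Lie algebra $\gg$ at $p$ is
reductive. Then a family of independent commuting holomorphic functions on $M$
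with complete hamiltonian vector fields has at most $b(\gg)-\nu(\gg)$ members.
\end{thm}

\begin{proof}
Let $C$ be the algebra generated by such a family, with $l$ members. Since $M$
is Stein, there is a holomorphic map $\Phi\colon M\to\gg^*=\mathrm T_pM$ with
$\Phi(p)=0$ whose differential at $p$ is the identity. It identifies a
neighborhood of $p$ with a ball $\Omega$. By Proposition \ref{complete}, $C$ is a
Cauchy algebra on $\Omega$. The linear part of the Poisson tensor $\Pi$ on
$\Omega$ is the Lie--Poisson tensor.

Let $B\subseteq S(\gg)$ be the linear span of the $\ini f$, for $0\ne f\in C$.
This is a Poisson commutative algebra, and $\trdeg B\ge l$ by Proposition
\ref{ziglin}. Let $h=\sum\ini f_i$, where $f_i\in C$ has order $m_i$. On
$\eps^{-1}\Omega$, let
\[
\Pi_\eps(x)=\eps^{-1}\Pi(\eps x),\qquad
h_\eps(x)=\sum_i\eps^{-m_i}f_i(\eps x).
\]
As $\eps\to0$, these converge, uniformly on compact sets, to the Lie--Poisson
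tensor and to $h$. Up to a constant factor, the $\Pi_\eps$-hamiltonian vector
field of $h_\eps$ arises by dilation from the $\Pi$-hamiltonian vector field of
$\sum\eps^{-m_i}f_i\in C$. It therefore has the Cauchy property. By Proposition
\ref{limit}, so does $\xi_h$ on $\gg^*$. Thus $B$ is a Cauchy algebra, and
Theorem \ref{poly}(2) applies.
\end{proof}

\begin{thm}
\label{main}
For a complex reductive Lie algebra $\gg$, the following are equivalent.
\begin{enumerate}
\item No simple ideal of $\gg$ is of type $G_2$, $F_4$, $E_6$, $E_7$, or $E_8$.
\item The invariants of some chain of subalgebras of $\gg$, reductive or not,
include an integrable system.
\item There is an integrable system of polynomials on $\gg^*$ whose hamiltonian
vector fields are complete.
\item There is an integrable system of entire functions on $\gg^*$ whose
hamiltonian flows exist for all real times.
\item Some regular coadjoint orbit carries $n$ independent commuting regular
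functions whose hamiltonian vector fields are complete.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition \ref{classical} shows that (1) implies (2), and Proposition
\ref{thimm} shows that (2) implies (3). Plainly (3) implies (4), and restriction
to a general orbit shows that (3) implies (5).

By a theorem of Forstneri\v c \cite[\S 2]{Fo}, a holomorphic vector field on
$\CC^N$ whose flow exists for all real times is complete. Hence Theorem
\ref{stein2}, for $M=\gg^*$ and $p=0$, shows that (4) implies (1).

Suppose (5). The closure $X$ of the orbit is a fiber of $\chi$. It is normal,
and the orbit is its regular locus, so the functions extend to $X$. By
Proposition \ref{complete}, they generate a Cauchy algebra. It has transcendence
degree $n$, and Theorem \ref{poly}(1) gives $\nu(\gg)=0$.
\end{proof}

\begin{rema}
The dual of the standard Poisson Lie group of $\gg$ is an affine algebraic
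group whose Poisson tensor vanishes at the neutral element, with cotangent Lie
algebra $\gg$. Hence Theorem \ref{stein2} also excludes multiplicative
Gelfand--Tsetlin systems for the exceptional types.
\end{rema}

\begin{rema}
For $G_2$, the bound $b(\gg)-\nu(\gg)=7$ is attained. As an
$\mathfrak{sl}_3$-module, $\gg$ is
$\mathfrak{sl}_3\oplus\CC^3\oplus(\CC^3)^*$, and so a general point has zero
isotropy subalgebra in $\mathfrak{sl}_3$. At such a point, the projection of
the coadjoint orbit to $\mathfrak{sl}_3^*$ is a submersion. Hence the five
Gelfand--Tsetlin functions of $\mathfrak{sl}_3$ and the two basic invariants of
$\gg$ are independent. By Proposition \ref{thimm}, they commute and have
complete flows.
\end{rema}

\section{Comparison with commutative subalgebras of the enveloping algebra}

Following Drozd--Futorny--Ovsienko \cite{DFO}, a commutative subalgebra $C$ of
$U(\gg)$ is a {\em Harish-Chandra subalgebra\/} when, for every $u\in U(\gg)$,
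the bimodule $CuC$ is finitely generated on either side. The basic example is the
Gelfand--Tsetlin subalgebra of $U(\mathfrak{gl}_\ell)$, which has transcendence
degree $b(\mathfrak{gl}_\ell)$. We only need the weaker condition that $CuC$
have finite rank as a left module over the domain $C$. It holds as well
whenever $U(\gg)$ is a Galois ring over $C$ in the sense of \cite{FO}.

\begin{thm}
\label{quantum}
Let $\gg$ be reductive, and let $C$ be a commutative unital subalgebra of
$U(\gg)$ such that, for every $u\in\gg$, the left $C$-module $CuC$ has finite
rank. Then
\[
\trdeg C\le b(\gg)-\nu(\gg).
\]
\end{thm}

Thus the enveloping algebra of an exceptional Lie algebra has no
Harish-Chandra subalgebra of transcendence degree $b(\gg)$.

\begin{proof}
The algebra $B=\gr C\subseteq S(\gg)$ is Poisson commutative. Let $f$ be the
symbol of a non-zero $c\in C$, and let $u\in\gg$. We claim that there is a
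relation
\begin{equation}
\label{linear}
\sum_{j=0}^kb_j\,\xi_f^j(u)=0,\qquad b_j\in B,\quad b_k\ne0 .
\end{equation}
This is clear when some $\xi_f^j(u)$ is zero. Otherwise $\xi_f^j(u)$ is the
symbol of $\ad(c)^ju$, for every $j$. These elements lie in $CuC$, so they
satisfy a non-trivial relation $\sum c_j\ad(c)^ju=0$ with $c_j\in C$. The terms
of highest degree yield \eqref{linear}.

Let $f_1,\dots,f_l$ be a transcendence basis of $B$ that consists of symbols.
Let $\Delta\in B$ be the product of the leading coefficients $b_k$, as $f$
ranges over the $f_i$ and $u$ over a basis of $\gg$. Every member of $B$ is
constant along the integral curves of $\xi_{f_i}$. By \eqref{linear}, along a
local integral curve in $Y^\circ=\{\Delta\ne0\}$, each linear coordinate
satisfies a non-trivial linear differential equation with constant coefficients
and hence extends to an entire function. Thus the $\xi_{f_i}$ are complete on
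$Y^\circ$. By Proposition \ref{complete}, $\CC[f_1,\dots,f_l]$ is a Cauchy
algebra on $\gg^*$. Proposition \ref{growth} and Theorem \ref{poly}(2) now give
$\trdeg C\le l\le b(\gg)-\nu(\gg)$.
\end{proof}

\end{document}
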